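# Asymptotic stability for two-dimensional Boussinesq systems around the Couette flow over a non-slip wall: a logarithmic threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-dimensional Navier–Stokes Boussinesq system near the Couette flow in $\mathbb T\times(0,\infty)$, with the non-slip boundary condition and with viscosity and thermal diffusivity $\nu$. We prove that analytic perturbations with $\|u_{in}\|+\nu^{-1/3}\|\theta_{in}\|\le|\log\nu|^{-C}$ return to the Couette flow, with inviscid damping and enhanced dissipation. Thus no power of $\nu$ is required of the velocity, in spite of the boundary layer. This is new already for the Navier–Stokes equations, where earlier non-slip results assume size $\nu^{1/2}$. For fixed data of size $\varepsilon$, the same estimates justify the inviscid limit up to time $\exp(\varepsilon^{-c})$.

## 1. Introduction

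We consider the Navier–Stokes Boussinesq system in $\Omega=\{(x,y):x\in\mathbb T,\ y>0\}$:
$$
\begin{cases}\partial_tV+V\cdot\nabla V-\nu\Delta V+\nabla P=-\rho e_2,\quad \nabla\cdot V=0,\\ \partial_t\rho+V\cdot\nabla\rho-\nu\Delta\rho=0,\\ V|_{y=0}=0,\quad \rho|_{y=0}=1.\end{cases}\tag{1.1}
$$
Here $V$ is the velocity, $P$ the pressure, $\rho$ the temperature and $e_2=(0,1)$. The Couette flow $V_s=(y,0)$, $\rho_s=1$, $P_s=-y$ is a steady solution. The perturbation $u=V-V_s$, $\theta=\rho-1$ solves
$$
\begin{cases}\partial_tu+y\partial_xu+(u^2,0)+u\cdot\nabla u-\nu\Delta u+\nabla p=-\theta e_2,\quad\nabla\cdot u=0,\\ \partial_t\theta+y\partial_x\theta+u\cdot\nabla\theta-\nu\Delta\theta=0,\\ (u,\theta)|_{y=0}=0,\quad (u,\theta)|_{t=0}=(u_{in},\theta_{in}).\end{cases}\tag{1.2}
$$
By the solution of (1.2) we mean its unique global solution of finite energy. The vorticity $\omega=\partial_yu^1-\partial_xu^2$ obeys
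$$
\partial_t\omega+y\partial_x\omega+u\cdot\nabla\omega-\nu\Delta\omega=\partial_x\theta .\tag{1.3}
$$
A perturbation of size $\varepsilon$ typically creates vorticity of size $\varepsilon\nu^{-1/2}$ at the wall. For $\varepsilon\gg\nu^{1/2}$ this far exceeds the vorticity of the Couette flow itself.

We first review earlier work. For the Navier–Stokes equations on $\mathbb T\times\mathbb R$, the Couette flow is stable under Sobolev perturbations of size $\nu^{1/3}$ [19]. It is also stable under Gevrey perturbations of size independent of $\nu$, by the work of Bedrossian, Masmoudi and Vicol [4], which builds on the inviscid result [3]. Bedrossian, He, Iyer and Wang [2] extended this to a channel with the Navier boundary condition, which produces no strong boundary layer. For the Euler equations with walls, see [10, 13]. For the Boussinesq system, see [8, 21] on $\mathbb T\times\mathbb R$, where the admissible sizes of $(u,\theta)$ have reached $(\nu^{1/3},\nu^{2/3})$, and [25] for the Navier condition.

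With the non-slip condition, Chen, Li, Wei and Zhang [7] proved stability for size $\nu^{1/2}$ in a channel; see also [1] for the linear problem and [14] for monotone shears. Masmoudi, Zhai and Zhao [18] obtained the sizes $(\nu^{1/2},\nu^{11/12})$ for the Boussinesq system, and attributed the restriction $\nu^{1/2}$ to the boundary. The temperature exponent was lowered to $5/6$ in the infinite channel [15]. To our knowledge, the literature contains no improvement of the velocity exponent $1/2$ in any regularity class; see the discussion in [11].

We show that for analytic data over one wall the velocity exponent is zero. For $0<r<1$ and $f$ holomorphic in $\{|\mathrm{Im}\,x|<r,\ |\arg y|<r\}$, let
$$
\|f\|_r=\sup\,(1+|y|)^2\big(|f|+|\partial_yf|\big)
$$
over that set. The data are always real, vanish at $y=0$, and satisfy $\nabla\cdot u_{in}=0$. Their vorticity need not vanish at the wall. We write $f_k$ for the Fourier coefficients in $x$, $f_{\neq}=f-f_0$, and $\langle t\rangle=1+t$.

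**Theorem 1.1.** *For each $r$ there are $K,c,\nu_0>0$ such that, if $0<\nu\le\nu_0$ and*
$$
\varepsilon:=\|u_{in}\|_r+\nu^{-1/3}\|\theta_{in}\|_r\le|\log\nu|^{-2K},
$$
*then the solution of (1.2) satisfies, for all $t\ge0$,*
$$
\|u\|_{L^2}+\nu^{-1/3}\|\theta\|_{L^2}\le\varepsilon|\log\nu|^K,
$$
$$
\langle t\rangle\|u^1_{\neq}\|_{L^2}+\langle t\rangle^2\|u^2\|_{L^2}+\nu^{-1/3}\|\theta_{\neq}\|_{L^2}\le\varepsilon|\log\nu|^Ke^{-c\nu^{1/3}t}.
$$
*Moreover, $(u,\theta)\to0$ in $L^2$ as $t\to\infty$.*

The main step is the following pointwise result, which is uniform as $\nu\to0$.

**Theorem 1.2.** *For each $r$ there are $K,c_0,T_0>0$ with the following property. Let $T\ge T_0$, $0<\nu T^3\le(\log T)^4$ and $\varepsilon:=\|u_{in}\|_r+T\|\theta_{in}\|_r\le(\log T)^{-2K}$. Put $\varepsilon_*=\varepsilon(\log T)^K(1+y)^{-2}$. Then for $0<t\le T$,*
$$
|u|+|\partial_xu|+T|\theta|\le\varepsilon_*,\qquad \langle t\rangle|u^1_{\neq}|+\langle t\rangle^2|u^2|+T|\theta_{\neq}|\le\varepsilon_*e^{-c_0\nu^{1/3}t},
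$$
$$
|\omega|\le\varepsilon_*\Big(1+\frac{\nu}{(\sqrt{\nu t}+y)^3}\Big).
$$

**Corollary 1.3.** *Let $\theta_{in}=0$, let $u_{in}$ be independent of $\nu$ with $\varepsilon=\|u_{in}\|_r$ small, and let $T=\exp(\varepsilon^{-1/(2K)})$. As $\nu\to0$, $u$ converges in $C([0,T];L^2)$ to the corresponding solution of the Euler equations.*

**Remark 1.4.** Theorem 1.1 does not contain the results of [7, 18], which treat Sobolev data and two walls. Our proof uses both analyticity and the presence of a single wall. For Sobolev data above $\nu^{1/2}$, a boundary layer instability is found in [5], with a small force and assuming a numerically checked spectral property.

**Remark 1.5.** The factor $\nu^{1/3}$ for the temperature is natural. Without a wall, the linearized system has the solution $\omega=t\partial_x\theta$. A temperature perturbation much larger than $\nu^{1/3}$ therefore produces more vorticity than the Couette flow has before it dissipates.

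**Remark 1.6.** The classical inviscid limit theorems for analytic data [20, 23], and for vorticity supported away from the wall [17], hold for short times. We have not optimized $K$, and we do not decide whether the logarithm in Theorem 1.1 can be removed.

The usual analysis of mixing measures regularity with the field $\partial_y+t\partial_x$. The flow induced by the boundary layer is not mixed, so it is not regular in this sense. We use instead the scaling field
$$
S=y\partial_y-t\partial_t .
$$
It is tangent to the wall and annihilates both $x-ty$ and $x$, so one analytic norm controls the interior and the layer together. Two integrations by parts along $S$, combined with the double divergence form of the nonlinearity, give the decay $t^{-2}$ of the stream function. The radius of analyticity then decreases like $\log t$, and no weights adapted to individual resonances are needed.

Several ingredients are borrowed. Coordinates following the mean flow come from [3], though our choice of them is different. The use of a shrinking radius follows [6], and a logarithmic loss of radius appears for the Prandtl equation in [12]. Analyticity in a sector is used in [16, 20, 23]. The splitting into an interior part and a wall corrector follows [1, 7], and the unknown $(\partial_y+|D_x|)\psi$ goes back to [24].

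Section 2 contains the linear estimates. In Section 3 we prove Theorem 1.2 by a contraction argument and then deduce Theorem 1.1.

## 2. Space-time estimates of the linearized Boussinesq equations

Throughout, $T$ is large, $L=\log T$ and $\nu T^3\le L^4$. Constants $C,c$ depend at most on $r$. **We write $a\lesssim b$ for $a\le CL^Cb$.** A quantity is called *small* if it is at most $L^{-C}$ for a sufficiently large $C$.

In Sections 2.1–2.5 the vertical variable is called $v$, and $0<t\le T$. Let $\Delta=\partial_x^2+\partial_v^2$ and $\mathcal L=\partial_t+v\partial_x-\nu\Delta$. On a mode $k\ne0$, let $\Delta^{-1}$ be the Dirichlet inverse, and set
$$
\gamma=(\nu k^2)^{1/3},\quad\Gamma=\gamma+\nu k^2,\quad\Lambda=\partial_v-|k|,\quad\Lambda^{-1}f=-\int_v^\infty e^{-|k|(z-v)}f(z)\,dz .
$$

### 2.1. Function spaces

We use the weights
$$
\delta=\sqrt{\nu\langle t\rangle},\quad b=\frac{\nu}{(\delta+v)^2},\quad m=1+\frac bv,\quad \varpi=\min(1,v+T^{-1}),
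$$
and the functions
$$
\ell=v\,(1+\langle t\rangle^4v^4)^{-1/4},\quad\phi=(\langle t\rangle\ell)^4\le1,\quad\beta=\frac\nu{\nu+v^3}.
$$
Thus $\ell$ is comparable to $\min(v,\langle t\rangle^{-1})$. The weight $b$ measures the velocity in the layer and is comparable to $\min(\langle t\rangle^{-1},\nu v^{-2})$. Directly from the definitions,
$$
\begin{gathered}\delta\lesssim\nu^{1/3}\lesssim T^{-1},\qquad vb+\int_0^\infty b\,dv\lesssim\langle t\rangle^{-2},\qquad m\lesssim(\langle t\rangle\ell)^{-1},\\ (1-\beta)m\le1,\qquad\beta m\le\nu v^{-3},\qquad v\beta m\lesssim b .\end{gathered}\tag{2.1}
$$

Let $S=v\partial_v-t\partial_t$ and $f_{n,k}=S^nf_k/n!$. We consider functions for which all $f_{n,k}$ are continuous in $t,v>0$. Fix sufficiently small constants $\lambda\le r/8$ and $c_0$, and put
$$
\kappa=\frac{\lambda}{2\log\langle T\rangle},\qquad M_{n,k}(t)=\lambda^ne^{\lambda|k|}\langle t\rangle^{-\kappa(n+|k|)}\exp\big(c_0\nu^{1/3}t\,1_{k\ne0}\big).
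$$
For a weight $\mu(t,v)>0$ and $j=0,1$, define
$$
\|f\|_{j,\mu}=\sum_{n\ge0,\,k\in\mathbb Z}(1+n+|k|)^j\sup_{t,v}M_{n,k}(t)\frac{(1+v)^2|f_{n,k}(t,v)|}{\mu(t,v)} .
$$
For boundary data we drop the variable $v$. For initial data we take the supremum at $t=0$ only.

We write $f=\mathcal O_j(\mu)$ when this norm is finite. **In each linear statement, the norms in the conclusion are $\lesssim$ the sum of the norms in the hypotheses.** Four rules will be used constantly.

**(R1)** Since $M_{n+n',k+k'}\le M_{n,k}M_{n',k'}$, we have $\|ff'\|_{j,\mu\mu'}\le\|f\|_{j,\mu}\|f'\|_{j,\mu'}$.

**(R2)** $\|Sf\|_{0,\mu}+\|\partial_xf\|_{0,\mu}\le C\|f\|_{1,\mu}$.

**(R3)** Integration against $d\tau/\langle\tau\rangle$ recovers this derivative, because
$$
\int_0^t\Big(\frac{\langle\tau\rangle}{\langle t\rangle}\Big)^{\kappa(n+|k|)}\frac{d\tau}{\langle\tau\rangle}\le\frac{CL}{1+n+|k|}.
$$

**(R4)** The $f_{n,k}$ are the Taylor coefficients in $\sigma$ of $f^\sigma_k(t,v)=f_k(e^{-\sigma}t,e^\sigma v)$. Let $\mathcal K$ be a multiplication or integral operator acting mode by mode, and define $\mathcal K^\sigma$ by $(\mathcal Kf)^\sigma=\mathcal K^\sigma f^\sigma$. If its kernel extends holomorphically to $|\sigma|\le2\lambda$, then
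$$
(\mathcal Kf)_{n,k}=\sum_{l\le n}\frac1{2\pi i}\oint_{|\sigma|=2\lambda}\sigma^{-l-1}\mathcal K^\sigma f_{n-l,k}\,d\sigma .
$$
Since $M_{n,k}\le\lambda^lM_{n-l,k}$, it suffices to estimate $\mathcal K^\sigma f_{n,k}$ uniformly in $\sigma$.

Rule (R4) applies to multiplication by powers of $t,v,\langle t\rangle,\ell,\beta,1-\beta$, and to all the explicit kernels below. In these kernels the oscillating factors, such as $e^{-ik(t-\tau)v}$, are independent of $\sigma$. The real exponents are only multiplied by powers of $e^\sigma$, which changes the constants in our bounds and nothing else. We therefore write those bounds for $\sigma=0$. Likewise $(\partial_vf)^\sigma=e^{-\sigma}\partial_vf^\sigma$, so derivatives may be estimated before or after taking Taylor coefficients.

All spatial kernels below decay exponentially on the unit scale, and so preserve the factor $(1+v)^{-2}$. On nonzero modes, all time kernels decay at least like $e^{-c\nu^{1/3}(t-\tau)}$, which absorbs the last factor of $M_{n,k}$.

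### 2.2. Four model estimates

The first lemma recovers vertical derivatives from the equation.

**Lemma 2.1.** *Let $\mu=m$ or $\varpi$. If $f=\mathcal O_1(\mu)$ and $\mathcal Lf=\mathcal O_0(\mu/\langle t\rangle)$, then $v\partial_vf_0=\mathcal O_0(\mu)$ and*
$$
f=\mathcal O_1(\mu),\qquad f_v=\mathcal O_0(\mu/\ell),\qquad f_{vv}=\mathcal O_0\big(\mu\,(v^{-2}+(\nu t)^{-1})\big).\tag{2.2}
$$

We abbreviate (2.2) to $f=\mathcal O_*(\mu)$.

*Proof.* We claim that for $a>0$, $d\ge0$, $\xi\in\mathbb R$ and $f\in C_c^2(\mathbb R)$,
$$
a\|f''\|_\infty+\|f'+i\xi f\|_\infty+d\|f\|_\infty\le C\|-af''+f'+i\xi f+df\|_\infty .\tag{2.3}
$$
Evaluating at a maximum of $|f|^2$ bounds the third term. We may then assume $d=0$, and by scaling $a=1$. By continuity we may also assume $\xi\neq0$.

The characteristic roots are $r_\pm=\frac12(1\pm\sqrt{1+4i\xi})$. With $p=\mathrm{Re}\sqrt{1+4i\xi}>1$, they satisfy
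$$
|r_\pm|^2=\tfrac12p(p\pm1)=p\,|\mathrm{Re}\,r_\pm|\le|r_+-r_-|\,|\mathrm{Re}\,r_\pm| .
$$
The operator $(\partial-r_\pm)^{-1}$ has norm $|\mathrm{Re}\,r_\pm|^{-1}$ on $L^\infty$. By partial fractions, $\partial^2(\partial-r_+)^{-1}(\partial-r_-)^{-1}$ has norm at most $3$. This proves (2.3).

Since $t\partial_t=v\partial_v-S$, on the mode $k$ we have
$$
\mathcal Pf:=-\nu tf_{vv}+v(\partial_v+ikt)f+\nu tk^2f=Sf+t\mathcal Lf=\mathcal O_0(\mu).
$$
Given $v_0$, rescale it to $1$ and apply (2.3) to $\eta^2f$, where $\eta$ is a cutoff to a fixed short interval around $1$. The error from freezing the coefficient $v$ is absorbed on the left. The commutator with $\eta^2$ is handled by the interpolation inequality $\|\eta f'\|_\infty\le\epsilon\|(\eta^2f)''\|_\infty+C_\epsilon\sup_{\mathrm{supp}\,\eta}|f|$. Thus at $v_0$, with an absolute constant,
$$
\nu t|f_{vv}|+v_0|(\partial_v+ikt)f|+\nu tk^2|f|\le C\sup_{[v_0/2,\,2v_0]}\big(|\mathcal Pf|+(1+\nu t/v_0^2)|f|\big).
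$$

Apply this to $f_{n,k}$, using
$$
\mathcal Pf_{n,k}=(\mathcal Pf)_{n,k}+\sum_{l=1}^n\frac{\nu t}{l!}\big((-3)^l\partial_v^2-(-1)^lk^2\big)f_{n-l,k}.
$$
In the norm with the doubling weight $\mu(1+\nu t/v^2)$, truncated to finitely many $(n,k)$, the last sum carries a factor $C\lambda$ and is absorbed. This gives the bound for $f_{vv}$.

For $v^2\le\nu t$, interpolation bounds $vf_v$ with weight $\mu$. For $v^2\ge\nu t$, write $f_v=(\partial_v+ikt)f-iktf$ and use (R2). ∎

The fundamental solution of $\mathcal L$ on the whole line, from $z$ to $v$ in time $s$, is $e^{-iksz}E(s,v-z)$, where
$$
E(s,v)=(4\pi\nu s)^{-1/2}\exp\Big(-\frac{v^2}{4\nu s}-\frac{iksv}2-\frac{\nu k^2s^3}{12}-\nu k^2s\Big).
$$
Put $\mathcal G_s(v)=(\nu s)^{-1/2}e^{-cv^2/\nu s}$. Since $|ksv|\le v^2/\nu s+\nu k^2s^3$,
$$
|(s\partial_s)^l(v\partial_v)^{l'}E|\le C_{l,l'}\,\mathcal G_s(v)e^{-c\Gamma s}.\tag{2.4}
$$

We write $D^j\mathcal O_i(\mu)$ for a finite sum of terms $\partial_v^{j_1}\partial_x^{j_2}(v^{-j_3}F)$, with $j_1+j_2+j_3=j$ and $F=\mathcal O_i(\mu)$. For $j=1,2$, we say that $N$ is **of type $j$** if
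$$
N=D^j\mathcal O_0(\langle t\rangle^{-j-1})+\partial_xD^{j-1}\mathcal O_1(\langle t\rangle^{-j}).\tag{2.5}
$$
The next lemma is the source of inviscid damping.

**Lemma 2.2.** *Let $\mu=1$ or $\varpi$, and let $N=\mathcal O_0(\mu/\langle t\rangle)$ and $f_{in}=\mathcal O_1(\mu)$ have no zero mode. Extend them by zero to $v<0$, and solve $\mathcal Lf=N$, $f(0)=f_{in}$ on the whole line. Then on $v>0$:*

*(i) $f=\mathcal O_1(\mu)$;*

*(ii) if $N$ is of type 1, then $\Lambda^{-1}f=\mathcal O_1(\langle t\rangle^{-1})$;*

*(iii) if $N$ is of type 2, then $\Delta^{-1}f=\mathcal O_1(\langle t\rangle^{-2})$.*

*The bound in (iii) also holds for any $f$ without zero mode such that $f=\mathcal O_1(1)$ and $f=D^2\mathcal O_1(\langle t\rangle^{-2})$.*

*Proof.* Part (i) follows from (2.4), (R3) and $\mathcal G_s*\varpi(|\cdot|)\lesssim\varpi$. It implies the other bounds for $t\le2$.

Fix $n,k,v$ and $t\ge2$, and write $s=t-\tau$. Let $\chi(z)$ be the kernel at $v$ of $\Lambda^{-1}$ if $j=1$, or of $\Delta^{-1}$ if $j=2$, extended by zero to $z<0$. By (R4), we must estimate
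$$
I=\int_0^t\!\!\int_0^\infty e^{-iksz}X(s,z)N_{n,k}(\tau,z)\,dz\,d\tau,\qquad X(s,z)=\int\chi(z+z')E(s,z')\,dz',
$$
and the analogous term with the initial data.

For $0\le a\le j$ and each fixed $l$, we have
$$
\int_{1/t}^\infty\Big(|k|+\frac1z\Big)^{j-a}|\partial_z^a(s\partial_s)^lX|\frac{dz}{(1+z)^2}+t^j\int_0^{2/t}|X|\,dz\lesssim\frac{e^{-c\Gamma s}}{(1+v)^2}.\tag{2.6}
$$
Indeed, the measures $|k|^{j-a}\partial_z^a\chi$ have bounded mass against $e^{c|z-v|}$. For $a<j$ we also have $|\partial_z^a\chi|\le Cz_+^{j-1-a}e^{-c|z-v|}$. Convolution replaces $z_+$ by $z+\delta$, and $\delta\lesssim1/t$. So the powers of $1/z$ cost only a logarithm.

By (2.6), the region $z\le2/t$ contributes as claimed. We insert a smooth cutoff in $tz$ to $z\ge1/t$. A smooth partition in $\tau/t$ then splits $I$ into an early part, $\tau\le2t/3$, and a late part, $\tau\ge t/3$.

An *amplitude of order $i$* will mean a finite sum of terms $k^{a_1}z^{-a_2}\partial_z^{a_3}(s\partial_s)^l(\text{cutoffs}\cdot X)$ with $a_1+a_2+a_3\le i$, whose coefficients are smooth functions of $\tau/t$. Amplitudes of order at most $j$ obey the weighted $L^1_z$ bound (2.6).

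In the integration variables, $S=z\partial_z-\tau\partial_\tau$ is divergence free, and
$$
Se^{-iksz}=-iktz\,e^{-iksz}.\tag{2.7}
$$

*The early part.* Here $s\ge t/3$, so $\tau\partial_\tau$ is a bounded multiple of $s\partial_s$. Integrate by parts $j$ times with (2.7). This gives $t^{-j}$ times amplitudes of order $j$, multiplied by $S^lN_{n,k}=\frac{(n+l)!}{n!}N_{n+l,k}$ with $l\le j$. The ratio $M_{n,k}(t)/M_{n,k}(\tau)$ contains a factor at most $(7/9)^{\kappa(n+|k|)}$, which absorbs all powers of $n$ and $k$. Integrating against $d\tau/\langle\tau\rangle$ gives the claim. The initial data are treated in the same way, with $z\partial_z$ in place of $S$.

*The late part.* Here $\langle\tau\rangle$ is comparable to $t$. Insert (2.5) and move the $z$-derivatives onto $e^{-iksz}X$ and the cutoffs. We obtain two kinds of integrals:
$$
\iint e^{-iksz}(ks)^iX_{j-i}F_{n,k},\qquad\iint e^{-iksz}\,k\,(ks)^iX_{j-1-i}F'_{n,k}.\tag{2.8}
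$$
Here $X_l$ is an amplitude of order $l\ge0$, $F=\mathcal O_0(\langle t\rangle^{-j-1})$ and $F'=\mathcal O_1(\langle t\rangle^{-j})$. By (2.7),
$$
\iint e^{-iksz}\,ks\,\Phi=\iint e^{-iksz}\frac1{iz}\Big(\frac stS+\frac{\tau-s}t\Big)\Phi,\qquad\frac stS=\frac st\,z\partial_z+\frac\tau t\,s\partial_s .\tag{2.9}
$$
There is no boundary term at $\tau=t$, since $s$ vanishes there.

Each use of (2.9) removes one factor $ks$, raises the order of the amplitude by one, and applies $\frac stS$ at most once to $F$ or $F'$. These derivatives are paid for by the shrinking radius. Indeed $\langle\tau\rangle/\langle t\rangle\le e^{-s/2t}$, so for $l\le2$,
$$
M_{n,k}(t)e^{-c\Gamma s}\Big(\frac st\Big)^l|S^lF_{n,k}(\tau)|\lesssim e^{-\kappa(n+|k|)s/4t}M_{n+l,k}(\tau)|F_{n+l,k}(\tau)| .
$$
After $i$ uses of (2.9), the first integral in (2.8) therefore contributes the factor
$$
t^{-j-1}\int_0^te^{-\kappa(n+|k|)s/4t}\,ds\lesssim\frac{t^{-j}}{n+|k|},
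$$
which turns the $\mathcal O_0$ norm into the required $\mathcal O_1$ norm.

In the second integral, $i$ uses of (2.9) leave $k$ times an amplitude of order $j-1$. Split it smoothly into $|k|s\le2$ and $|k|s\ge1$. Estimate the first piece directly. In the second, write $k=ks\cdot s^{-1}$ and use (2.9) once more. The resulting factor is
$$
t^{-j}\Big(1+\int_{1/|k|}^\infty e^{-\kappa|k|s/4t}\frac{ds}s\Big)\lesssim t^{-j}.
$$
This proves (ii) and (iii). The last assertion follows from (2.6) with $\chi$ in place of $X$, using the first hypothesis for $z\le2/t$ and the second for $z\ge1/t$. ∎

The third lemma treats forces concentrated in the layer. Let $d(t)=\nu^{2/3}t\,1_{k\neq0}$. This artificial damping satisfies $d\lesssim\delta$ and $\exp(-\int_\tau^td)\le C\exp(-\nu^{1/3}(t-\tau)1_{k\ne0})$.

**Lemma 2.3.** *Let $F$ and $v\Lambda F$ be $\mathcal O_0(b/\langle t\rangle)$, where $\Lambda=\partial_v$ on the zero mode. The solution of $(\partial_t-\nu\Delta+d)w=F$ with zero initial and Dirichlet data satisfies*
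$$
w,\ v\Lambda w=\mathcal O_1(b),\qquad\Lambda w=\mathcal O_0(b/\delta).
$$

*Proof.* Let $H$ be the kernel given by the method of images. Integration by parts gives $v\Lambda HF=H(z\Lambda F)+\widetilde HF$, where $\widetilde H=(v\partial_v+z\partial_z+1-|k|(v-z))H$. Apart from the damping factor,
$$
|H|+|\widetilde H|+\sqrt{\nu s}\,|\Lambda H|\le C\min(1,z/\sqrt{\nu s})\,\mathcal G_s(v-z),\qquad s=t-\tau .
$$
We claim that
$$
\int_0^\infty\min(1,z/\sqrt{\nu s})\,\mathcal G_s(v-z)\,b(\tau,z)\,dz\lesssim b(t,v).
$$
If $\langle\tau\rangle\ge\langle t\rangle/2$ or $z\ge\delta(t)$, then $b(\tau,z)\le Cb(t,z)$, and $b(t,\cdot)$ varies slowly on the scale $\delta(t)\ge\sqrt{\nu s}$. In the remaining case $\sqrt{\nu s}$ is comparable to $\delta=\delta(t)$, and the contribution is at most
$$
C\delta^{-2}e^{-cv^2/\delta^2}\int_0^\delta\frac{\nu z\,dz}{(\sqrt\nu+z)^2}\lesssim b(t,v).
$$
The lemma follows from (R3) and $\int_0^t(\nu s)^{-1/2}\langle\tau\rangle^{-1}d\tau\lesssim1/\delta$. ∎

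The last lemma provides the wall correctors. We use the following fact about the integrated Airy function $A_0(\zeta)=\int_{e^{i\pi/6}\zeta}^\infty\mathrm{Ai}$. It goes back to Romanov [22]; see [7, Lemmas 8.1 and 8.3].
$$
A_0(\zeta)\ne0\quad\text{and}\quad|A_0(\zeta+\xi)|\le e^{-\xi/3}|A_0(\zeta)|\qquad\text{for }\mathrm{Im}\,\zeta\le0,\ \xi\ge0.\tag{2.10}
$$

**Lemma 2.4.** *Let $h(t,x)$ have no zero mode. There are solutions $\omega^b=\Lambda w^b$ and $\vartheta^b$ of $\mathcal Lf=0$ in $v>0$, linear in $h$, with zero initial data and with $w^b=\vartheta^b=h$ at $v=0$. They have the following properties.*

*(i) If $h=\mathcal O_1(\langle t\rangle^{-1})$, then $w^b,\ v\omega^b=\mathcal O_1(b)$, and $(1+v)^2\langle t\rangle\sqrt{\nu t}\,\omega^b$ is bounded. If $h=\mathcal O_1(1)$, then $\vartheta^b=\mathcal O_1(1)$.*

*(ii) If $|h_k(t)|\le e^{-c_1\gamma t}$ for all $t\geq0$, with $c_1$ a sufficiently small constant, then for all $t\geq0$,*
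$$
|w^b_k|+|v\omega^b_k|+|v^2\partial_v\omega^b_k|+|\vartheta^b_k|\le Ce^{-c_1\gamma t-c|k|v/\gamma}.
$$

*Proof.* With $*$ denoting convolution in time, we look for
$$
\omega^b=(\partial_s+\Gamma)E*a,\qquad w^b=W*a,\qquad\vartheta^b=W'*a',
$$
where
$$
W=\Lambda^{-1}(\partial_s+\Gamma)E=\nu(\partial_v+|k|)E+\Lambda^{-1}\big((\Gamma-ikv)E\big),\qquad W'=\Big(\frac v{2s}-\frac{i\nu ks}2\Big)E .
$$
The second formula for $W$ uses $\mathcal LE=0$. The kernel $W'$ is $\nu\partial_z$ of the fundamental solution at $z=0$. The four kernels $W$, $W'$, $v(\partial_s+\Gamma)E$ and $v^2\partial_v(\partial_s+\Gamma)E$ are bounded by
$$
C\Big(\frac v{s\sqrt{\nu s}}+\sqrt{\frac\Gamma s}\Big)e^{-cv^2/\nu s-c\Gamma s}.\tag{2.11}
$$

As $v\to0$, the kernel $\frac v{2s}E$ tends to one half of the Dirac mass at $s=0$. So the boundary conditions become
$$
\tfrac12a+(\partial_sJ+\Gamma J)*a=-h,\qquad\tfrac12a'+W'(\cdot,0)*a'=h,\tag{2.12}
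$$
where $J(s)=\int_0^\infty e^{-|k|v}E(s,v)\,dv$ and $J(0+)=\frac12$. The second equation is solved by a Neumann series, since $\int_0^\infty|W'(s,0)|ds\le12^{-1/2}<\frac12$.

For the first equation, rescale time by $\Gamma$ and length by $\sqrt{\nu/\Gamma}$. Then $\mathcal L$ becomes $\partial_s+i\tilde kv-\partial_v^2+\alpha^2$, and $e^{-|k|v}$ becomes $e^{-\alpha v}$. The parameters lie on the compact curve $|\tilde k|^{2/3}+\alpha^2=1$, $\alpha\ge0$. The Laplace symbol of the equation is $(p+1)\widehat J(p)$. We show that it does not vanish for $\mathrm{Re}\,p\ge0$.

If $\tilde k=0$, then $\widehat J=[2\sqrt{p+1}(1+\sqrt{p+1})]^{-1}$. The case $\tilde k<0$ follows from $\tilde k>0$ by conjugation. If $\tilde k>0$, then $\widehat E(p,\cdot)$ is the decaying Green function of an Airy equation. For $v>0$ it is a multiple of $A_0'(\zeta+\tilde k^{1/3}v)$, where $\zeta=-i(p+\alpha^2)\tilde k^{-2/3}$ and $\mathrm{Im}\,\zeta\le0$.

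This multiple is not zero. Otherwise $\widehat E$ would solve the homogeneous Dirichlet problem on $v<0$, and would vanish identically by the energy identity. With $\alpha'=\alpha\tilde k^{-1/3}$, $\widehat J(p)$ is therefore a nonzero multiple of
$$
-A_0(\zeta)+\alpha'\int_0^\infty e^{-\alpha'\xi}A_0(\zeta+\xi)\,d\xi,
$$
which is nonzero by (2.10).

By the Paley–Wiener theorem [9, Chapter 2, Theorem 4.1], an element $\frac12+\mathcal K$ of the convolution algebra $\mathbb C\oplus L^1(\mathbb R_+)$ is invertible if its symbol has no zero in $\mathrm{Re}\,p\ge0$. By (2.11), our rescaled kernels form a compact subset of $L^1$. Invertibility, with uniform bounds and holomorphic dependence on $\sigma$, thus persists for $e^{cs}\mathcal K^\sigma$ when $c$ and $|\sigma|$ are sufficiently small.

Write the inverse as $2+\mathcal R$. The identity $s\mathcal R=-(2+\mathcal R)*(2+\mathcal R)*(s\mathcal K)$ then gives, in the original variables and for both equations in (2.12),
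$$
\int_0^\infty e^{c\Gamma s}|\mathcal R|\,ds+\sup_s\,se^{c\Gamma s}|\mathcal R|\le C.\tag{2.13}
$$
The function (2.11) also satisfies (2.13), uniformly in $v$. This remains true after extracting a factor $e^{-c|k|v/\gamma}$, or a factor $e^{-cv^2/\nu t}$ when $s\le t$. Convolution with a kernel satisfying (2.13) preserves the bounds $1$ and $e^{-c_1\gamma t}$, and preserves $\langle t\rangle^{-1}$ up to a logarithm. This proves (ii) and the $\mathcal O_1$ bounds in (i).

For the remaining bound on $\omega^b$, integrate $\partial_sE$ by parts on $s\le t/2$. Then use (2.4), $t\partial_ta=-Sa$ and $\Gamma t\lesssim k^2$. The powers of $k$ are summed with the factor $e^{\lambda|k|/2}$ in $M_{n,k}$. ∎

### 2.3. Space-time estimates for the vorticity

Let $B(t,v)$ satisfy, with small norms,
$$
(v\partial_v)^l(B-1)=\mathcal O_1(\phi\,t/\langle t\rangle),\qquad l\le3.\tag{2.14}
$$
Put $\mathcal E=(B\partial_v)^2-\partial_v^2=(B^2-1)\partial_v^2+BB_v\partial_v$.

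**Proposition 2.5.** *Let $N$ have no zero mode, be of type 2, and satisfy*
$$
N=\mathcal O_0(m/\langle t\rangle),\qquad N=\partial_v\mathcal O_0(\langle t\rangle^{-2})+\partial_x\mathcal O_0(\langle t\rangle^{-2})+\mathcal O_0(\langle t\rangle^{-1}).\tag{2.15}
$$
*Let $\omega_{in}=\mathcal O_1(1)$ be the vorticity of a non-slip field without zero mode. Then the problem*
$$
\mathcal L\omega=N,\quad(\Delta+\mathcal E)\psi=\omega,\quad\psi|_{v=0}=\psi_v|_{v=0}=0,\quad\omega(0)=\omega_{in}
$$
*has a solution with*
$$
\omega=\mathcal O_*(m),\quad\psi=\mathcal O_1\Big(\frac{\ell}{\langle t\rangle}\Big),\quad\psi_x,\psi_v=\mathcal O_1\Big(\frac1{\langle t\rangle}\Big),\quad\psi_{vv}=\mathcal O_1\Big(\frac1{\langle t\rangle\ell}\Big).\tag{2.16}
$$
*Moreover, for data of unit norm,*
$$
(1+v)^2|\omega|\lesssim1+\langle t\rangle^{-1}(\nu t)^{-1/2}.\tag{2.17}
$$
*The linear solution operator is Lipschitz in $B$.*

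*Proof.* First replace the elliptic equation by $\Delta\psi=\omega+f$, where $f$ is given, $f=\mathcal O_1(1)$ and $f=D^2\mathcal O_1(\langle t\rangle^{-2})$. We construct $\omega=\omega^0+\omega^1+\omega^b$.

*The force in the layer.* Let $F=\Lambda^{-1}(\beta N)$. The first bound in (2.15) and (2.1) give
$$
F=\mathcal O_0(\nu v^{-2}/\langle t\rangle),\qquad v\Lambda F=\mathcal O_0(b/\langle t\rangle).
$$
The second representation in (2.15) gives $F=\mathcal O_0(\langle t\rangle^{-2})$ after an integration by parts, because $\int|\beta'|=1$ and $\int\beta\lesssim T^{-1}$. Hence $F=\mathcal O_0(b/\langle t\rangle)$. Let $w^0$ be given by Lemma 2.3, and let $\omega^0=\Lambda w^0$.

*The interior part.* The remaining force is
$$
N^1=N-\mathcal L\omega^0=(1-\beta)N-(v\partial_x-d)\omega^0 .
$$
Its last term is $\mathcal O_0(b)$. By (2.1), $N^1=\mathcal O_0(\langle t\rangle^{-1})$ and $N^1-N=v^{-2}\mathcal O_0(\langle t\rangle^{-3})$. So $N^1$ is of type 2.

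Let $\omega^1$ be the solution in Lemma 2.2 with force $N^1$ and data $\omega_{in}$, and let $\psi^1=\Delta^{-1}(\omega^1+f)$. Then $\psi^1=\mathcal O_1(\langle t\rangle^{-2})$, while $\omega^1,\psi^1_{xx},\psi^1_{vv}=\mathcal O_1(1)$. By interpolation, $\psi_x^1,\psi^1_v=\mathcal O_1(\langle t\rangle^{-1})$.

*The wall corrector.* Take $\omega^b,w^b$ from Lemma 2.4 with $h=-\psi^1_v|_{v=0}$. Set $\psi=\psi^1+\psi^2$, where
$$
\psi^2=\int_0^ve^{-|k|(v-z)}(w^0+w^b)\,dz=\Delta^{-1}(\omega^0+\omega^b).
$$
Both boundary conditions hold. Since $w^0+w^b=\mathcal O_1(b)$, (2.1) gives $\psi^2=\mathcal O_1(\langle t\rangle^{-2})$ and $\psi_x^2,\psi^2_v=\mathcal O_1(\langle t\rangle^{-1})$.

The kernel of $\Delta^{-1}$ is bounded by $C\min(z,|k|^{-1})e^{-c|k||v-z|}$, so $k^2\Delta^{-1}$ preserves the weight $1/v$. Thus $\psi^2_{vv}=\mathcal O_1(1/(\langle t\rangle v))$. Integrating $\psi_v$ from the wall supplies the factor $\ell$ in the bound for $\psi$. Lemma 2.1 completes (2.16), and (2.17) follows from Lemmas 2.3 and 2.4.

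Finally, if $\psi$ satisfies (2.16), then $f=-\mathcal E\psi$ satisfies our two assumptions on $f$, with a small factor coming from (2.14). It also vanishes at $t=0$. A Neumann series concludes the proof. ∎

### 2.4. Space-time estimates for $\theta$

**Proposition 2.6.** *Let $N=\mathcal O_0(\varpi/\langle t\rangle)$ be of type 1, and let $\Theta_{in}=\mathcal O_1(\varpi)$. The solution of $\mathcal L\Theta=N$, $\Theta|_{v=0}=0$, $\Theta(0)=\Theta_{in}$ satisfies*
$$
\Theta=\mathcal O_*(\varpi),\qquad\Lambda^{-1}\Theta_{\neq}=\mathcal O_1(\langle t\rangle^{-1}).
$$
*In particular, $T^{-1}\partial_x\Theta$ is an admissible force in Proposition 2.5.*

*Proof.* For the zero mode, use the Dirichlet heat kernel and (R3). For the other modes, Lemma 2.2 gives a solution that is $\mathcal O_1(\varpi)$, obeys the second bound, and has boundary value $\mathcal O_1(T^{-1})$. Lemma 2.4 removes this value with a corrector that is $\mathcal O_1(T^{-1})$. Then apply Lemma 2.1.

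The force $T^{-1}\partial_x\Theta$ is $\mathcal O_0(\langle t\rangle^{-1})$. It is of type 2 because it equals $\partial_x\Lambda(T^{-1}\Lambda^{-1}\Theta_{\ne})$. ∎

### 2.5. Space-time estimates for the mean flow

The mean flow does not decay, so we absorb its smooth part into the coordinates. Fix $\eta\in C_c^\infty(-1,1)$ with integral $1$, and let
$$
\Pi Q(t,v)=\int\eta(\xi)\,Q(t,ve^{\xi/L^2})\,d\xi .
$$
This operator commutes with $S$. To a small function $Q(t,v)=\mathcal O_1(1)$ we associate
$$
G=\frac{\phi\ell}{\langle t\rangle}\Pi Q,\qquad Y=v-\int_0^tG\,d\tau,\qquad B=\frac1{Y_v},\qquad g=BG.\tag{2.18}
$$
Each derivative $v\partial_v$ of $\Pi Q$ costs a factor $CL^2$, and $\phi$ increases with $t$. Hence (2.14) holds, and
$$
(v\partial_v)^lG,\ (v\partial_v)^lg=\mathcal O_1(\phi\ell/\langle t\rangle),\qquad l\le3.\tag{2.19}
$$
These norms are $\lesssim\|Q\|_{1,1}$, and the dependence on $Q$ is Lipschitz.

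**Proposition 2.7.** *Let $R(t,v)$ and $q_{in}(v)$ satisfy, with small norms,*
$$
R=\mathcal O_0(\ell m/\langle t\rangle),\quad R_v=\mathcal O_0(m/\langle t\rangle),\quad q_{in}=\mathcal O_1(\ell),\quad q_{in}'=\mathcal O_1(1).
$$
*There is $Q=\mathcal O_1(1)$, linear in $(R,q_{in})$, such that the solution of*
$$
q_t-\nu q_{vv}=R-G+\nu BB_v,\qquad q|_{v=0}=0,\qquad q(0)=q_{in}\tag{2.20}
$$
*satisfies $q=\mathcal O_1(\langle t\rangle^{-1})$ and $q_v=\mathcal O_*(m)$. The function $q_v$ also obeys (2.17), and $q$ is Lipschitz in the data.*

*Proof.* Let $R^1=(1-\beta)R$. By (2.1), $R^1=\mathcal O_0(\ell/\langle t\rangle)$ and $R^1_v=\mathcal O_0(\langle t\rangle^{-1})$. Define $Q$ by
$$
\partial_t(\ell Q)=R^1-G,\qquad \ell Q|_{t=0}=q_{in}.
$$
Since $\ell_t=-\phi\ell/\langle t\rangle$, this reads
$$
\langle t\rangle Q_t=\phi\,(Q-\Pi Q)+\langle t\rangle R^1/\ell .
$$
This is a linear equation with a bounded generator, so its solution has finite norm.

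Now $Q-\Pi Q$ is $L^{-2}$ times a bounded superposition of dilates of $vQ_v=SQ+tQ_t$. Therefore
$$
\|\langle t\rangle Q_t\|_{0,1}\le CL^{-2}\big(\|Q\|_{1,1}+\|\langle t\rangle Q_t\|_{0,1}\big)+C\|R^1\|_{0,\ell/\langle t\rangle}.
$$
On the other hand, (R3) gives $\|Q\|_{1,1}\le C\|q_{in}\|_{1,\ell}+CL\|\langle t\rangle Q_t\|_{0,1}$. For large $L$, these two inequalities bound $Q$.

The force in (2.20) equals $\beta R+\nu BB_v+\partial_t(\ell Q)$. Lemma 2.3 applies to $\beta R$. The other two forces vanish at $v=0$, and their $v$-derivatives are $\mathcal O_0(\langle t\rangle^{-1})$. By the Neumann heat kernel, they and the data contribute $\mathcal O_1(1)$ to $q_v$.

Since $\nu BB_v=\mathcal O_1(\nu\langle t\rangle)$, this force contributes $\mathcal O_1(\nu\langle t\rangle^2)\subset\mathcal O_1(\langle t\rangle^{-1})$ to $q$. Let $H(t)$ be the Dirichlet heat semigroup. After an integration by parts in time, the rest of $q$ is
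$$
H(t/2)(\ell Q)(t/2)+\int_0^{t/2}H'(t-\tau)(\ell Q)(\tau)\,d\tau+\int_{t/2}^tH(t-\tau)(R^1-G)\,d\tau .
$$
Each term is $\mathcal O_1(\langle t\rangle^{-1})$. Here we use $\ell\le\langle\tau\rangle^{-1}$, the kernel bound $|H'(s)|\le C\mathcal G_s/s$, and (R3). Lemma 2.1, applied to $q_v$, ends the proof. ∎

### 2.6. Decay near a shear flow

For $t\ge T$ we return to the variable $y$, and we assume $\nu T^3=L^4$. Let $U(t,y)$ and $\bar\Theta(t,y)$ be smooth and odd in $y$. Assume that $\|\bar\Theta'\|_{L^2}\le\nu^{-1}$ and that
$$
\epsilon:=\sup_{t\ge T}\big(\|U'-1\|_\infty+\|U''\|_1+\|yU'''\|_1+\|\bar\Theta'\|_\infty+\|y\bar\Theta''\|_\infty\big)\tag{2.21}
$$
is small. Let $\mathcal T(t,\tau)$ be the propagator of $\mathcal L_U=\partial_t+ikU-\nu(\partial_y^2-k^2)$ on the whole line. We write $\|\cdot\|_{TV}$ for the total variation.

**Lemma 2.8.** *Let $k\neq0$ and $s=t-\tau$. Then $|\mathcal T(t,\tau)f|\le Ce^{-c\gamma s}e^{\nu s\partial_y^2}|f|$. For bounded $f$ and integrable $\chi$,*
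$$
\Big|\int\chi\,\mathcal T(t,\tau)f\,dy\Big|\le\frac{Ce^{-c\gamma s}}{|k|s}\sup_z\|\chi\,f(\cdot+z)\|_{TV}.
$$

*Proof.* Let $\mathsf B_\rho$ be a Brownian motion of variance $2\nu\rho$. The Feynman–Kac formula gives
$$
\mathcal T(t,\tau)f(y)=e^{-\nu k^2s}\,\mathbb E\Big[f(y+\mathsf B_s)\exp\Big(-ik\int_0^sU(t-\rho,y+\mathsf B_\rho)\,d\rho\Big)\Big].
$$
Let $n=\lfloor\gamma s\rfloor$. Condition on $\mathsf B$ at the times $j/\gamma$, $j\le n$, and on the path after $n/\gamma$. Then $\mathsf B$ is a fixed path $\bar{\mathsf B}$ plus independent bridges $\mathsf b_j$ on $n$ intervals $I_j$ of length $1/\gamma$.

The conditional expectation of the exponential is $e^{-ik\Phi}\prod_jp_j$, where $\Phi(y)=\int_0^sU(t-\rho,y+\bar{\mathsf B}_\rho)d\rho$ and
$$
p_j(y)=\mathbb E\exp\Big(-ik\int_{I_j}\big[U(t-\rho,y+\bar{\mathsf B}+\mathsf b_j)-U(t-\rho,y+\bar{\mathsf B})\big]d\rho\Big).
$$
Since $|k|\int_{I_j}\mathbb E|\mathsf b_j|\le C$, we have $p_j=e^{-1/12}+O(\epsilon)$ and $\|p_j'\|_1\le C\epsilon$. So the supremum and the total variation of $\prod p_j$ are at most $Ce^{-c\gamma s}$. This proves the first bound. The second follows by one integration by parts in $y$, because $\Phi'\ge s/2$ and $\|\Phi''\|_1\le s$. ∎

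**Proposition 2.9.** *Linearize (1.2), in the unknowns $(u,T\theta)$, at $((U-y,0),\bar\Theta)$. On nonzero modes, the propagator from $t_0\ge T$ to $t$ has $L^2$ norm at most $\nu^{-C}e^{-c\nu^{1/3}(t-t_0)}$.*

*Proof.* A solution $\mathcal W=(u,\vartheta)$ of the linearized system satisfies
$$
\tfrac12\tfrac d{dt}\|\mathcal W\|_{L^2}^2+\nu\|\nabla \mathcal W\|_{L^2}^2\le\tfrac34\|\mathcal W\|_{L^2}^2.\tag{2.22}
$$
This settles the cases $\nu k^2>1$ and $t\le t_0+1$. Let $\nu k^2\le1$, and multiply the solution by $\min(t-t_0,1)$. We are led to
$$
\mathcal L_U\omega=ikU''\psi+ikT^{-1}\vartheta+F_1,\qquad\mathcal L_U\vartheta=ik\bar\Theta'\psi+F_2,\qquad\Delta\psi=\omega,
$$
with zero initial data and $\psi=\psi_y=\vartheta=0$ at the wall. The $F_i$ are supported in $[t_0,t_0+1]$. By (2.22), their $L^2_{t,y}$ norms are at most $C\nu^{-1/2}\|\mathcal W(t_0)\|_{L^2}$.

We look for $\omega=\omega^1+\omega^b$ and $\vartheta=\vartheta^1+\vartheta^b$. Let $\psi^1=\Delta^{-1}\omega^1$ on $y>0$. The correctors come from Lemma 2.4, started at $t_0$, with boundary values $-\psi^1_y$ and $-\vartheta^1$ respectively. With $\mathcal If=\int_{t_0}^t\mathcal T(t,\tau)f\,d\tau$, we require
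$$
\begin{aligned}\vartheta^1&=\mathcal I\big[F_2+ik\bar\Theta'\psi-ik(U-y)\vartheta^b\big],\\ \omega^1&=\mathcal I\big[F_1+ikU''\psi-ik(U-y)\omega^b+ikT^{-1}(\vartheta^1+\vartheta^b)\big].\end{aligned}\tag{2.23}
$$
All terms in brackets except $\vartheta^1$ are extended by zero to $y<0$.

We show that (2.23) is a contraction for the norm
$$
Z=\sup_te^{c_1\gamma(t-t_0)}\big(\|(k\psi^1,\psi_y^1)\|_\infty+|\vartheta^1(t,0)|\big).
$$
The time weight passes through all the kernels, and we omit it. By Lemma 2.4(ii), $|k\psi|+|\psi_y|+|\psi/y|\le CZ$. The values of $k\psi^1$ and $\psi^1_y$ have the form $\int\chi\omega^1$, with $\|\chi\|_{TV}+|k|\|\chi\|_1\le C$. Note also that $\mathcal I^2f=\int_{t_0}^t(t-\tau)\mathcal T(t,\tau)f\,d\tau$. Lemma 2.8 now gives the following contributions to $Z$.

1. The functions $U''\psi$ and $1_{y>\nu}(U-y)\omega^b$ have total variation $\lesssim\epsilon Z$. They contribute $\lesssim\epsilon Z\int_0^\infty\min(1,s^{-1})e^{-c\gamma s}ds\lesssim\epsilon Z$.
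2. The function $1_{y<\nu}(U-y)\omega^b$ has $L^1$ norm at most $C\nu Z$. It contributes at most $C\nu|k|\gamma^{-1}Z\le C\nu^{1/2}Z$.
3. The functions $\bar\Theta'\psi$ and $(U-y)\vartheta^b$ are bounded by $C\epsilon Zy$. They contribute to $\vartheta^1(t,0)$ at most $C\epsilon Z|k|\int_0^\infty\sqrt{\nu s}\,e^{-c\gamma s}ds\le C\epsilon Z$.
4. For $f=\bar\Theta'\psi$ we have $\|f'\|_\infty+|k|\|f\|_\infty\le C\epsilon Z$, so $\|\chi f(\cdot+z)\|_{TV}\le C\epsilon Z/|k|$. Through $k^2T^{-1}\mathcal I^2$, it contributes at most $C\epsilon Z/(\gamma T)\le C\epsilon Z$.
5. We have $\|\vartheta^b\|_1\le CZ\gamma/|k|$ and $\|y\vartheta^b\|_1\le CZ\gamma^2/k^2$. So the two terms of $\omega^1$ containing $\vartheta^b$ contribute at most $CZ/T$.

Hence (2.23) has a solution with $Z\le\nu^{-C}\|\mathcal W(t_0)\|_{L^2}$. The first bound of Lemma 2.8, applied to (2.23), then bounds $\vartheta^1$ and $\omega^1$ in $L^2$, with the same decay and a further power of $\nu^{-1}$. Lemma 2.4(ii) does the same for $w^b$ and $\vartheta^b$.

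Finally, $(\partial_y+|k|)\psi$ and $\vartheta$ are locally bounded, vanish at the wall, and solve heat equations with locally square integrable forces. They are therefore $L^2_tH^1_y$ up to the wall. So the solution we have constructed is the energy solution. ∎

## 3. Nonlinear stability

### 3.1. Proof of Theorem 1.2

We use the coordinate $y=Y(t,v)$ of (2.18), with $Q$ as an additional unknown. Then $\partial_y=B\partial_v$, and the time derivative at fixed $y$ is $\partial_t+g\partial_v$.

Write the total mean velocity as $y+u^1_0=v+q$. Let $\psi$ be the stream function of $u_{\neq}$, and let $\Theta=T\theta$. In this subsection $\omega$ stands for $\omega_{\neq}$. Set
$$
\tilde\nabla=(\partial_x,B\partial_v),\quad\tilde u=(q+B\psi_v,-\psi_x),\quad\tilde\omega=Bq_v+\omega,\quad\mathcal C=\nu\mathcal E-g\partial_v .
$$
The total velocity is $(v,0)+\tilde u$ and the total vorticity is $B+\tilde\omega$. The mean of the first momentum equation is $(\partial_t-\nu\partial_y^2)u^1_0=(\psi_x\omega)_0$. Thus (1.2) becomes (2.20) together with
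$$
\mathcal L\Theta=N',\qquad\mathcal L\omega=N+T^{-1}\Theta_x,\qquad\omega=(\Delta+\mathcal E)\psi,\tag{3.1}
$$
where
$$
\begin{aligned}N&=\mathcal C\omega+BB_v\psi_x-(\tilde u\cdot\tilde\nabla\tilde\omega)_{\neq},\\ N'&=\mathcal C\Theta-\tilde u\cdot\tilde\nabla\Theta,\\ R&=\mathcal Cq+(1-B)G+(\psi_x\omega)_0 .\end{aligned}
$$

For $\mathsf X=(Q,q,\Theta,\psi,\omega)$, let $\|\mathsf X\|$ be the sum of the norms in (2.16) and in
$$
Q=\mathcal O_1(1),\quad q=\mathcal O_1(\langle t\rangle^{-1}),\quad q_v=\mathcal O_*(m),\quad\Theta=\mathcal O_*(\varpi).
$$
We call a real $\mathsf X$ *admissible* if $\|\mathsf X\|$ is small and the last relation in (3.1) holds.

**Proposition 3.1.** *If $\mathsf X$ is admissible, then $N$, $N'$ and $R$ satisfy the hypotheses of Propositions 2.5, 2.6 and 2.7 respectively, with norms $\lesssim\|\mathsf X\|^2$. For two admissible elements, the differences have norms $\lesssim(\|\mathsf X_1\|+\|\mathsf X_2\|)\|\mathsf X_1-\mathsf X_2\|$.*

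*Proof.* *Size of $N$ and $N'$.* We have $\tilde u=\mathcal O_1(\langle t\rangle^{-1})$ and $\tilde u^2=\mathcal O_0(\ell/\langle t\rangle)$. By (R1), (R2) and (2.2),
$$
\tilde u\cdot\tilde\nabla\tilde\omega=\mathcal O_0(m/\langle t\rangle),\qquad\tilde u\cdot\tilde\nabla\Theta=\mathcal O_0(\varpi/\langle t\rangle),\qquad\tilde u\cdot\tilde\nabla\tilde u=\mathcal O_0(\langle t\rangle^{-2}).\tag{3.2}
$$
The last bound uses $\partial_v\tilde u=\mathcal O_0(1/(\langle t\rangle\ell))$.

If $f=\mathcal O_*(\mu)$, then (2.14), (2.19) and $\nu\lesssim\langle t\rangle^{-3}$ give
$$
\mathcal Cf=\mathcal O_0\big(\mu\phi\,(\langle t\rangle^{-1}+\nu\ell^{-2})\big)\subset\mathcal O_0(\mu\phi^{1/2}/\langle t\rangle).\tag{3.3}
$$
Here the factor $t$ in (2.14) cancels the singularity $1/t$ in (2.2). Since $m\phi^{1/4}\lesssim1$, we get $\mathcal C\omega=\mathcal O_0(\langle t\rangle^{-1})$. The same bound holds for $BB_v\psi_x$, because $B_v=\mathcal O_1(\langle t\rangle)$. This gives the required sizes of $N$ and $N'$.

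The second representation in (2.15) follows from (3.2), the bound on $B_v$, and
$$
\tilde u\cdot\tilde\nabla\tilde\omega=B\partial_v(\tilde u\cdot\tilde\nabla\tilde u^1)-\partial_x(\tilde u\cdot\tilde\nabla\tilde u^2).
$$

*$N$ is of type 2.* By (2.14) and (2.19), the factors $B$ and $g$ may be moved through $\partial_v$ within the classes $D^j\mathcal O_i$. Since $\tilde u$ is divergence free in $(x,y)$, with curl $\tilde\omega$,
$$
\tilde u\cdot\tilde\nabla\tilde\omega=(\partial_y^2-\partial_x^2)(\tilde u^1\tilde u^2)+\partial_x\partial_y\big((\tilde u^1)^2-(\tilde u^2)^2\big).
$$
The product $\tilde u^1\tilde u^2$ is $\mathcal O_0(\langle t\rangle^{-3})$ and the squares are $\mathcal O_1(\langle t\rangle^{-2})$. This is exactly the form (2.5).

Admissibility gives $\omega=\tilde\nabla\cdot\tilde\nabla\psi=D\mathcal O_1(\langle t\rangle^{-1})$. Hence the other terms satisfy
$$
g\omega_v=D^2\mathcal O_1(\langle t\rangle^{-3}),\qquad\nu\mathcal E\omega=D^2\mathcal O_1(\nu\phi m),\qquad BB_v\psi_x=\partial_xv^{-1}\mathcal O_1(\langle t\rangle^{-2}),
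$$
and $\nu\phi m\lesssim\langle t\rangle^{-3}$.

*$N'$ is of type 1.* This follows from
$$
\tilde u\cdot\tilde\nabla\Theta=\partial_x(\tilde u^1\Theta)+B\partial_v(\tilde u^2\Theta),\quad g\Theta_v=D\mathcal O_1(\langle t\rangle^{-2}),\quad\nu\mathcal E\Theta=D\mathcal O_0(\nu\phi/\ell),
$$
and $\nu\phi/\ell\lesssim\langle t\rangle^{-2}$.

*The term $R$.* We have $\mathcal Cq=\mathcal O_0(m\phi(\ell/\langle t\rangle+\nu/\ell))\subset\mathcal O_0(\ell m/\langle t\rangle)$. Its derivative
$$
\partial_v\mathcal Cq=\mathcal Cq_v+\nu(B^2)_vq_{vv}+\big(\nu(BB_v)_v-g_v\big)q_v
$$
obeys (3.3) with $\mu=m$. Next, $\psi_x\omega=\mathcal O_0(\ell m/\langle t\rangle)$ and $\psi_{xv}\omega+\psi_x\omega_v=\mathcal O_0(m/\langle t\rangle)$. The term $(1-B)G$ is covered by (2.14) and (2.19).

Every expression above is a product of at least two factors that vanish at $\mathsf X=0$ and are Lipschitz in $\mathsf X$. This gives the quadratic bounds and the bounds for differences. ∎

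We now prove Theorem 1.2. By Cauchy's estimates and the boundary condition, the initial data satisfy the hypotheses of Propositions 2.5–2.7, with $q_{in}=(u^1_{in})_0$ and with norms at most $C\varepsilon$.

Given an admissible $\mathsf X$, compute $N,N',R$. Define a new $(Q,q)$ by Proposition 2.7 and a new $\Theta$ by Proposition 2.6. Then define a new $(\psi,\omega)$ by Proposition 2.5, using the new $B$ and the new $\Theta$. The result satisfies the last relation in (3.1) and has norm $\lesssim\varepsilon+\|\mathsf X\|^2$.

Choose $C_1$ large, and then $K$ large. By Proposition 3.1, this map is a contraction on the complete set of admissible $\mathsf X$ with $\|\mathsf X\|\le L^{C_1}\varepsilon$. Its fixed point solves (2.20) and (3.1).

Since $Y(t,0)=0$ and $Y_v$ is close to $1$, we may return to the variable $y$, which is comparable to $v$. We have $u=(v-Y,0)+\tilde u$, and the vorticity of $u$ is $B-1+\tilde\omega$. The bounds on $u$ and $\theta$ follow from the definition of $\|\mathsf X\|$. The bound on the vorticity follows from $m\le1+\nu v^{-3}$ and (2.17).

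It remains to identify this solution. The vorticity is $\lesssim(1+y)^{-2}\big(1+\min(y^{-1},(\nu t)^{-1/2})\big)$, so $u\in L^2(0,T;H^1_0)$. The function $\Theta$ is bounded and solves a Dirichlet heat equation with a square integrable force, so it also lies in $L^2(0,T;H^1_0)$. Hence $(u,\theta)$ is the energy solution of (1.2). ∎

*Proof of Corollary 1.3.* Theorem 1.2 applies for all $\nu\le T^{-3}$. It bounds $(1+y)^2u$ uniformly, and it bounds $\nabla u$ uniformly on $y\ge\nu^{1/3}$. The equation bounds $\partial_tu$ against compactly supported solenoidal test fields. So the family is precompact in $C([0,T];L^2)$ as $\nu\to0$.

Each limit is a Lipschitz solution of the Euler equations near the Couette flow, tangent to the wall, with data $u_{in}$. Such a solution is unique by the energy estimate. ∎

### 3.2. Proof of Theorem 1.1

Choose $T$ large with $\nu T^3=L^4$. Then $L\sim\frac13|\log\nu|$ and $T=\nu^{-1/3}L^{4/3}$. After enlarging $K$, Theorem 1.2 applies and gives the result for $t\le T$. Moreover,
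$$
\varsigma:=e^{-c_0\nu^{1/3}T}=e^{-c_0L^{4/3}}
$$
is smaller than any fixed power of $\nu$ when $\nu_0$ is sufficiently small.

*The reference flow.* Let $U-y$ and $\bar\Theta$ solve the heat equation for $t\ge T/2$, starting from the odd extensions of $u^1_0(T/2)$ and $\Theta_0(T/2)$. We claim that (2.21) holds with $\epsilon\lesssim\varepsilon$.

Let $y_*=\sqrt{\nu T}=L^2/T$. We treat two cases together. Either $f=\partial_yu^1_0$, $\mu=1$ and $p=1$; or $f=\Theta_0$, $\mu=y$ and $p=\infty$. At $t=T/2$ and for $y\ge y_*$, Section 3.1 and Lemma 2.1 give
$$
|f|+y|f_y|+y|(Sf)_y|\lesssim\varepsilon\mu(1+y)^{-2}.
$$
Also $(\partial_t-\nu\partial_y^2)f=F$, where $F=\partial_y(\psi_x\omega_{\neq})_0$ or $\partial_y(\psi_x\Theta_{\neq})_0$. In the same region, $|F|\lesssim\varepsilon\varsigma(1+y)^{-4}$.

Eliminating $t\partial_t$ by means of $S$, we get
$$
\nu t\,\xi=af_y-Sf,\qquad\xi:=f_{yy}+F/\nu,\quad a:=Y_v\,(v+tg).
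$$
Here $a$ is comparable to $y$ and $|a_y|\le C$. Differentiating gives
$$
\nu t\,\xi_y-a\xi=-aF/\nu+a_yf_y-(Sf)_y .
$$
Since $\xi$ is bounded at infinity, integration from infinity yields
$$
|\xi(y)|\le\sup_{[y,\infty)}\Big(\frac{|F|}\nu+\frac{|a_yf_y-(Sf)_y|}a\Big).
$$
Hence $y^2|f_{yy}|\lesssim\varepsilon\mu(1+y)^{-2}$ for $y\ge y_*$.

With a cutoff, we can therefore split the extension of $f(T/2)$ as $f_1+f_2$, where
$$
\mathrm{supp}\,f_1\subset[-2y_*,2y_*],\qquad\|f_1\|_p\lesssim\varepsilon y_*,\qquad\|f_2'\|_p+\|yf_2''\|_p\lesssim\varepsilon .
$$
For $f_1$ we used $\Theta=\mathcal O_1(\varpi)$ and the bound $\|\partial_yu^1_0(T/2)\|_\infty\lesssim\varepsilon$ from Theorem 1.2. The latter also gives $\|U'-1\|_\infty\lesssim\varepsilon$.

For $t\ge T$, the heat flow is convolution with a Gaussian $\mathsf G$ of width at least $cy_*$. So $\mathsf G*f_1$ satisfies the bound stated for $f_2$. The same holds for $\mathsf G*f_2$, because
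$$
y(\mathsf G*f_2)''=\mathsf G*(yf_2'')+(y\mathsf G)'*f_2'.
$$
Finally, $\|\bar\Theta'\|_2\le Cy_*^{-1}\|\Theta_0(T/2)\|_2\le\nu^{-1}$. This proves the claim.

*The remainder.* Let $\mathcal W=(u-(U-y,0),\ \Theta-\bar\Theta)$. On $[T/2,T]$, its zero mode solves a heat equation with zero data, forced by products of nonzero modes. Thus
$$
\|\mathcal W(T)\|_{L^2}\lesssim\varepsilon\varsigma .
$$
For $t\ge T$, $\mathcal W$ solves the linearized system of Proposition 2.9 with a force $\nabla\cdot\mathcal F$, where $\mathcal F$ is quadratic in $\mathcal W$.

Let $c_2\le c_0$ be less than half the constant $c$ of that proposition. On an interval $[T,T']$, put
$$
\mathcal X=\|e^{c_2\nu^{1/3}(t-T)}\mathcal W_{\neq}\|_{L^\infty L^2\cap L^2H^1},\qquad\mathcal Y=\|\mathcal W_0\|_{L^\infty L^2}.
$$
Ladyzhenskaya's inequality and the embedding $H^1\subset L^\infty_yL^2_x$ give
$$
\|e^{c_2\nu^{1/3}(t-T)}\mathcal F_{\neq}\|_{L^2L^2}\le C\mathcal X(\mathcal X+\mathcal Y).
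$$

To estimate $\mathcal X$, first solve the forced linear problem with an added damping term $2\mathcal W$, for which (2.22) suffices. The difference is forced by twice that solution, which lies in the weighted $L^2L^2$ space. Proposition 2.9 bounds the difference in $L^\infty L^2\cap L^2L^2$, and (2.22) bounds its gradient.

The zero mode solves a heat equation forced by the $y$-derivative of products of nonzero modes. Altogether,
$$
\mathcal X+\mathcal Y\le\nu^{-C}\big(\varepsilon\varsigma+(\mathcal X+\mathcal Y)^2\big).
$$
By continuity in $T'$, we get $\mathcal X+\mathcal Y\le2\nu^{-C}\varepsilon\varsigma$ on $[T,\infty)$. Since $2\nu^{-C}\varsigma^{1/2}\le\nu$, it follows that for $t\geq T$,
$$
\|\mathcal W_{\neq}(t)\|_{L^2}\le\varepsilon\nu\,e^{-c_2\nu^{1/3}t/2}\le\varepsilon\langle t\rangle^{-2}e^{-c_2\nu^{1/3}t/4}.
$$
The $L^2$ norms of $U-y$ and $\bar\Theta$ do not increase, so the estimates of Theorem 1.1 hold for all $t$.

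Finally, $U-y$, $\bar\Theta$ and $\mathcal W_0$ solve heat equations with $L^2$ data, and the only force is the $y$-derivative of a function in $L^2(T,\infty;L^2)$. They therefore tend to zero in $L^2$. This proves Theorem 1.1. ∎
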